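\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts}
\newcommand{\R}{{\mathbb R}}
\newcommand{\gA}{{\mathfrak A}}
\newcommand{\gC}{{\mathfrak C}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cJ}{{\cal J}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\bp}{{\mathbf p}}
\newcommand{\bx}{{\mathbf x}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}

\title{\huge Holomorphic Cocycles and the Area Law}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove the area law for the vacuum mutual information of interacting
quantum fields. Beyond the usual axioms we assume a stress-energy tensor
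and the split property at some distance. For a conformal net in $d\geq3$
spacetime dimensions, the mutual information across a spherical shell of
radius $R$ and width $\ell$ has exact order $(R/\ell)^{d-2}$, and the
coefficient of the area is at most an explicit multiple of the central
charge $C_T$. An upper bound of the same order holds for every convex
region. In a massive theory, the mutual information across a slab is
bounded by the area times a spectral integral of the energy density.
In two dimensions the method gives the optimal constant. The main tool
is an inequality for Connes cocycles: in a ground state, the energy of
the cocycle is bounded by the rate at which the relative entropy changes
with the region. No knowledge of the modular group is required.
\end{abstract}

\tableofcontents
\setcounter{section}{-1}

\section{Introduction.}
In \cite{L}, Longo obtained the Jones index of a superselection sector by
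analytic continuation of a Connes cocycle, and identified its logarithm
with an increment of black hole entropy. That formula concerns the change
produced by a charge. The entropy itself should be governed by geometry,
namely by the area of the horizon, and is not reached in this way. Here
we use the holomorphic properties of another cocycle, the one between
the vacuum and the product of its restrictions to two regions, to obtain
the area law.

{\it A heuristic preamble.}
Let two regions face each other across a gap of width $\ell$, and pretend
that the vacuum $\om=\langle\Om,\cdot\,\Om\rangle$ has a density $e^X$
with respect to the product state. The mutual information is $I=\om(X)$.
One region can be moved, while the other stays fixed, by a local charge $Q$
of the stress-energy tensor. Hence, with $H$ the Hamiltonian,
\[
|dI/d\ell|=|\om([Q,X])|\leq 2\,\|H^{-1/2}Q\Om\|\,\|H^{1/2}X\Om\|\ .
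\]
The first norm is given by a two-point function, and its square is
proportional to the area of the gap. The second involves the unknown modular
Hamiltonian of two regions. We shall see that locality and positivity of
the energy force
\[
\|H^{1/2}X\Om\|^2\leq 2\pi\,|dI/d\ell|\ .
\]
The unknown operator can then be eliminated:
\begin{equation}\label{heur}
|dI/d\ell|\leq 8\pi\,\|H^{-1/2}Q\Om\|^2\ .
\end{equation}
The paper gives a meaning to these steps and integrates (\ref{heur}).

{\it The area law.}
The law was found for free fields by Bombelli, Koul, Lee and Sorkin and by
Srednicki \cite{BKLS,Sr}. Its cutoff independent form says that $I$ grows
like $\text{Area}/\ell^{d-2}$, see \cite{CHMY}. It is supported by free
field calculations \cite{CH,AM} and by holography. The calculation in
\cite{BCM} indicates that it fails for generalized free fields, which have
no stress-energy tensor.

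General rigorous results have been of three kinds. Nuclearity conditions
give finiteness and upper bounds for entanglement measures
\cite{HS,PW,X}; note that a bound by the logarithm of the partition
function at inverse temperature $\ell$ is of order $\ell^{1-d}$, one power
too large. Hollands and Sanders gave lower bounds of area type \cite{HS}.
For chiral nets, the logarithmic law was proved by Longo and Xu for free
fermions and related nets \cite{LX}, and by Xu for all completely rational
nets \cite{X}. We know of no published upper bound of the order of the
area for general interacting theories in $d\geq3$.

{\it Conformal theories.}
Let $I(R,\ell)$ be the mutual information between a ball of radius $R$ and
the exterior of the concentric ball of radius $R+\ell$. Let $C_T$ be the
coefficient of the two-point function of the stress-energy tensor. For a
non-trivial conformal net in $d\geq3$ we prove (Theorem \ref{main})
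\[
0<\liminf_{\ell\to0}\frac{\ell^{d-2}I(R,\ell)}{\text{Area}}
\leq\limsup_{\ell\to0}\frac{\ell^{d-2}I(R,\ell)}{\text{Area}}
\leq\kappa_d\,C_T\ ,
\]
where
\begin{equation}\label{kappa}
\kappa_d=\frac{\pi^{(d+3)/2}}{2(d-2)\,\Gamma(\frac{d+3}{2})}\ .
\end{equation}
Thus $\kappa_3=\pi^3/4\approx7.75$ and $\kappa_4=2\pi^3/15\approx4.13$.
For comparison, the values computed for the free scalar field \cite{CH}
correspond to the ratios $4.18$ and $1.62$. The spectrum and the
interaction enter the upper bound only through the number $C_T$.

{\it Massive theories.}
Conformal symmetry is not essential. In a theory with a mass gap, the mutual
information across a slab, per unit area, is bounded by an integral of the
K\"all\'en--Lehmann measure of the energy density (Theorem \ref{massive}).
In two dimensions the entropic $c$-function is at most the ultraviolet
central charge (Corollary \ref{ctheorem}). An ultraviolet bound of this kind
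is a hypothesis in Kudler-Flam's proof of the entropic $c$-theorem
\cite{KF}. We assume no nuclearity, duality, energy inequality or
Bisognano--Wichmann property.

{\it Origin of the method.}
For a half-sided modular inclusion, Ceyhan and Faulkner \cite{CF} expressed
the null energy of a state moved by a Connes cocycle through the derivative
of the relative entropy; see also \cite{HL}. The bounded holomorphic function
of Lemma \ref{pick} is of the type used in their work and in the modular
chaos bound \cite{dBL}. The new step, Theorem \ref{energy}, compares two
such functions related by a time translation. Positivity of the energy
cancels their singularities, so that no half-sided modular structure is
needed. Two further ideas come from diffusion processes: bounding the
variance of a logarithmic density by the entropy production, as in
\cite{Sa}, and integrating a differential inequality along a path, as in
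\cite{LY}.

\section{The energy of a holomorphic cocycle.}
Scalar products are linear in the second variable, and $S(\cdot\|\cdot)$ is
Araki's relative entropy, for which we refer to \cite{OP}.

Let $\xi$ be a unit vector in a Hilbert space $\cK$, $\psi$ its vector state
and $\mu$ a normal state of $B(\cK)$. Call a von Neumann algebra $\cM$ on
$\cK$ {\it regular} if $\xi$ is separating for $\cM$ and
$\Lambda^{-1}\psi\leq\mu\leq\Lambda\psi$ on $\cM$ for some $\Lambda$.
Let $\Delta_\cM$ be the relative modular operator on $\overline{\cM\xi}$.
Thus $\cM\xi$ is a core for $\Delta_\cM^{1/2}$ and
$\|\Delta_\cM^{1/2}x\xi\|^2=\mu(xx^*)$. We set
\[
u_\cM(\tau)=(D\mu:D\psi)_\tau\in\cM,\qquad
S_\cM=S(\psi|_\cM\,\|\,\mu|_\cM)\ ,
\]
so that $u_\cM(\tau)\xi=\Delta_\cM^{i\tau}\xi$ and
$S_\cM=-\langle\xi,\log\Delta_\cM\,\xi\rangle$.

By Araki's theorem on relative Hamiltonians \cite{A}, there is a selfadjoint
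$X\in\cM$ with $\|X\|\leq\log\Lambda$ and
$\log\Delta_\cM=\log\Delta_\psi-X$, where $\Delta_\psi$ is the modular
operator of $\psi$. Consequently
\begin{equation}\label{araki}
X\xi=-\log\Delta_\cM\,\xi,\qquad S(\nu\|\mu)=S(\nu\|\psi)+\nu(X)
\end{equation}
for every normal positive functional $\nu$ of $\cM$.

\subsection{The function associated with an inclusion.}
The map $z\to v=\tanh\pi z$ sends the strip $0<\im z<\frac12$ onto the upper
half-plane, and the real axis onto $(-1,1)$.

\begin{Lemma}\label{pick}
Let $\cN\subset\cM$ be regular and
$F(\tau)=\langle u_\cM(\tau)\xi,u_\cN(\tau)\xi\rangle$. Then $F$ extends
holomorphically to $|\im z|<\frac12$, and for $0<\im z<\frac12$
\[
i(1-F(z))=\int_\R\frac{v}{1-\lambda v}\,d\nu(\lambda),\qquad v=\tanh\pi z,
\]
where $\nu$ is a positive measure of total mass $(S_\cM-S_\cN)/\pi$.
\end{Lemma}
\begin{proof}
As forms, $\Delta_\cM\geq\Lambda^{-1}\Delta_\psi$, hence
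$\Delta_\cM^{-1}\leq\Lambda\Delta_\psi^{-1}$. So $\xi$ is in the domain of
$\Delta_\cM^{\pm1/2}$, and likewise of $\Delta_\cN^{\pm1/2}$. Therefore
$F(z)=\langle\Delta_\cM^{i\bar z}\xi,\Delta_\cN^{iz}\xi\rangle$ is bounded
and continuous for $|\im z|\leq\frac12$ and holomorphic inside. Also
$F(0)=1$ and $F'(0)=i(S_\cM-S_\cN)$.

The two modular forms agree on the core $\cN\xi$. Hence every $\zeta$ in the
domain of $\Delta_\cN^{1/2}$ is in that of $\Delta_\cM^{1/2}$, with
$\|\Delta_\cM^{1/2}\zeta\|=\|\Delta_\cN^{1/2}\zeta\|$. Taking
$\zeta=\Delta_\cN^{i\tau-1/2}\xi$ gives $|F(\tau+\frac i2)|\leq1$.
Since $|F(\tau)|\leq1$ as well, $|F|\leq1$ for $0\leq\im z\leq\frac12$.

Thus $h(v)=i(1-F(z))$ has non-negative imaginary part in the upper
half-plane. It is holomorphic near $0$, with $h(0)=0$ and
$h'(0)=(S_\cM-S_\cN)/\pi$. The function $w\to h(-1/w)$ then has
non-negative imaginary part and is asymptotic to $-h'(0)/w$ at infinity.
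By Nevanlinna's theorem it is the Cauchy transform of a positive measure of
mass $h'(0)$, which gives the formula.
\end{proof}

\subsection{The energy bound.}
Now let $U(t)=e^{itH}$ with $H\geq0$ and $H\xi=0$, and assume that $\mu$ is
invariant under $\text{Ad}\,U(t)$.

\begin{Thm}\label{energy}
Let $\cM$ be regular and, for small $t>0$, let
$\cN_t\subset\cM\cap U(t)\cM U(-t)$ be von Neumann subalgebras. Suppose that
\[
\gamma\equiv\limsup_{t\downarrow0}\frac{S_\cM-S_{\cN_t}}{t}<\infty\ .
\]
Then, for all real $\tau$,
\begin{equation}\label{en}
\|H^{1/2}u_\cM(\tau)\xi\|^2\leq\frac{2\gamma}{\pi}\sinh^2\pi\tau,
\qquad\text{and}\qquad\|H^{1/2}X\xi\|^2\leq2\pi\gamma\ .
\end{equation}
\end{Thm}
\begin{proof}
Put $\xi_\tau=u_\cM(\tau)\xi$ and $\zeta_\tau=u_{\cN_t}(\tau)\xi$. By
invariance of the two states, the algebra $U(t)\cM U(-t)$ has relative
entropy $S_\cM$ and cocycle vector $U(t)\xi_\tau$. Apply Lemma \ref{pick} to
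the two inclusions of $\cN_t$. The functions
\[
h^t_+(v)=\frac it\bigl(1-\langle\xi_\tau,\zeta_\tau\rangle\bigr),\qquad
h^t_-(v)=\frac it\bigl(1-\langle U(t)\xi_\tau,\zeta_\tau\rangle\bigr),
\qquad v=\tanh\pi\tau,
\]
extend to the upper half-plane as $\int v(1-\lambda v)^{-1}d\nu^t_\pm$, with
positive measures of mass at most $\gamma/\pi+o(1)$. In particular
$|h^t_\pm(v)|\leq C|v|^2/\im v$, uniformly in $t$. Their boundary values
therefore form a bounded set of distributions, and pointwise convergence in
the half-plane implies convergence of the boundary values
\cite[Sect.~3.1]{Ho}.

For $-1<v<1$ we have
\begin{gather}
\|\zeta_\tau-\xi_\tau\|^2=2t\im h^t_+,\qquad
\|\zeta_\tau-U(t)\xi_\tau\|^2=2t\im h^t_-,\label{norms}\\
h^t_+-h^t_-=\frac it\langle\xi_\tau,(e^{-itH}-1)\xi_\tau\rangle+R_t,
\label{diff}
\end{gather}
where $|R_t|\leq t^{-1}\|(U(t)-1)\xi_\tau\|\,\|\zeta_\tau-\xi_\tau\|$.

{\it Step 1. The energy is locally integrable.}
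Fix $\chi\geq0$ in $C_c^\infty(-1,1)$. Let $P$ be the spectral measure of
$H$ in $\xi_\tau$, integrated against $\chi(v)dv$. It is a finite measure on
$[0,\infty)$. By (\ref{norms}), both
$\int\chi\|\zeta_\tau-\xi_\tau\|^2dv$ and
$\int\chi\|(U(t)-1)\xi_\tau\|^2dv$ are $O(t)$. So $\int\chi|R_t|dv=O(1)$,
and the real part of (\ref{diff}) gives $\int\sin(tE)\,dP(E)\leq Ct$ for all
small $t$. Integrating in $t$,
\[
\int\frac{1-\cos tE}{E}\,dP(E)\leq\frac{Ct^2}{2}\ .
\]
The integrand is non-negative because $H\geq0$. By Fatou's lemma
$\int E\,dP\leq C$.

{\it Step 2. The remainder vanishes.}
As $P$ has a first moment, dominated convergence gives
\[
\int\chi\|(U(t)-1)\xi_\tau\|^2dv=\int|e^{itE}-1|^2dP(E)=o(t)\ .
\]
Hence $\int\chi|R_t|dv\to0$. By (\ref{diff}), $h^t_+-h^t_-$ converges, as a
distribution on $(-1,1)$, to the non-negative, locally integrable function
$e(v)=\|H^{1/2}\xi_\tau\|^2$.

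{\it Step 3. The singularities cancel.}
Choose $t_n\to0$ such that $\nu_\pm^{t_n}$ converge vaguely to measures
$\nu_\pm$. Their masses are at most $\gamma/\pi$. For $\im v>0$ the kernel
$v(1-\lambda v)^{-1}$ vanishes as $|\lambda|\to\infty$. So $e$ is the
boundary value on $(-1,1)$ of
\[
\int\frac{d\sigma(\lambda)}{v^{-1}-\lambda},\qquad\sigma=\nu_+-\nu_-\ .
\]
Since $e$ is real, the Stieltjes inversion formula shows that $\sigma$
vanishes on $|\lambda|>1$. Thus, almost everywhere,
\[
e(v)=\int_{[-1,1]}\frac{v}{1-\lambda v}\,d\sigma(\lambda)\ .
\]
The right hand side is smooth, non-negative and zero at $v=0$. Its
derivative at $0$, which is $\sigma(\R)$, must vanish. The positive and
negative parts of $\sigma$ therefore have the same mass, at most
$\gamma/\pi$, and
\[
e(v)\leq\frac\gamma\pi\Bigl(\frac{|v|}{1-|v|}-\frac{|v|}{1+|v|}\Bigr)
=\frac{2\gamma}{\pi}\sinh^2\pi\tau\ .
\]
The form $\|H^{1/2}\cdot\|^2$ is lower semicontinuous, so this holds for
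every $\tau$. Finally $(\xi_\tau-\xi)/\tau\to-iX\xi$ and $H\xi=0$, and lower
semicontinuity gives the second inequality.
\end{proof}

\section{Mutual information in Quantum Field Theory.}
Let $\cO\to\gA(\cO)$ be a net of von Neumann algebras on a Hilbert space
$\cH$, indexed by the bounded open subsets of Minkowski spacetime $\R^d$. We
assume isotony, locality, Poincar\'e covariance, positivity of the energy
and irreducibility. The vacuum $\Om$ is unique and cyclic for every
$\gA(\cO)$. If $E\subset\R^{d-1}$ is a bounded open set at time zero,
$\gA(E)$ is the algebra of its domain of dependence. We also assume the
following two properties.

\smallskip
{\it Split property at some distance} \cite{DL}: For each double cone $\cO$
there are a double cone $\tilde\cO\supset\cO$ and a type I factor between
$\gA(\cO)$ and $\gA(\tilde\cO)$.

\smallskip
{\it Stress-energy tensor}: There is a tempered $\cH$-valued distribution
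$T_{\mu\nu}(x)\Om$, orthogonal to $\Om$, covariant, symmetric and conserved,
which satisfies the Ward identity in the vacuum. To state it, let $k$ be a
constant vector field and $\beta_s$ the corresponding automorphism group.
Let $\cO\subset\cO_1$. Call real functions $f^\nu\in C_c^\infty(\cO_1)$
{\it adapted} if $f^\nu=g(t)k^\nu$ in a neighborhood of the causal future
and past of $\overline\cO$, where $g\in C_c^\infty(\R)$ and $\int g=1$. We
require that $\eta=T_{0\nu}(f^\nu)\Om$ satisfy
\begin{equation}\label{ward}
\frac{d}{ds}\langle\Om,\beta_s(a)b\,\Om\rangle
=i\langle\eta,\beta_s(a)b\,\Om\rangle-i\langle\Om,\beta_s(a)b\,\eta\rangle
\end{equation}
for all $a\in\gA(\cO)$, $b\in\gA(\cO_1)'$ and all $s$ near $0$ for which
$f^\nu$ remains adapted to the moved region.

\smallskip
Equation (\ref{ward}) is the vacuum expectation value of the usual statement
that the local charge $Q=T_{0\nu}(f^\nu)$ generates the symmetry on
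$\gA(\cO)$ and commutes with $\gA(\cO_1)'$. Only the vector $Q\Om$ is used.

\subsection{A bounded approximation of the mutual information.}
Let $A$ and $B$ be commuting von Neumann algebras on $\cH$, with $\Om$
separating for $A\vee B$. On $\gC=A\otimes_{\max}B$ consider the states
\[
\om(a\otimes b)=\langle\Om,ab\,\Om\rangle,\qquad
\f(a\otimes b)=\langle\Om,a\Om\rangle\langle\Om,b\Om\rangle\ .
\]
The {\it mutual information} is $I(A,B)=S(\om\|\f)\in[0,\infty]$, computed
in $\gC^{**}$. For a split pair this is the usual definition. We do not
assume that it is finite.

For $0<\e<\frac12$ set
\[
\psi=(1-\e)\om+\e\f,\qquad\mu=\e\psi+(1-\e)\f,
\]
\[
I_\e(A,B)=S(\psi\|\mu)+\frac{1-\e}{\e}\,S(\f\|\mu)\ .
\]
For fixed $\e$ this quantity is bounded, and both terms increase with $A$
and $B$. Donald's identity (\ref{donald}) and convexity give
$I_\e\leq S(\psi\|\f)\leq I$. With lower semicontinuity we get
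\begin{equation}\label{lim}
I=\lim_{\e\to0}S(\psi\|\mu)=\lim_{\e\to0}I_\e\ .
\end{equation}

Represent $\gC$ on $\cK=\cH\oplus(\cH\otimes\cH)$ by
$a\otimes b\to ab\oplus(a\otimes b)$. The weak closure $\cM$ is a direct
summand of $\gC^{**}$. The state $\psi$ is given by the vector
$\xi=\sqrt{1-\e}\,\Om\oplus\sqrt\e\,(\Om\otimes\Om)$, which is separating for
$\cM$. We extend $\mu$ to $B(\cK)$ as a mixture of the vector states of the
two summands of $\xi$. Then $\cM$ is regular with $\Lambda=1/\e$. Write
$X=X_1\oplus X_2$ for the operator in (\ref{araki}), and put
$Y=X+\log\e\in\cM$. Thus $\|Y\|\leq2\log(1/\e)$.

For any state $\om'$ of $\gC$, let $I_\e[\om']$ be defined as above with
$\om'$ in place of $\om$ and the same $\f$. The next lemma is proved in the
appendix.

\begin{Lemma}\label{support}
$I_\e[\om']\geq I_\e[\om]+(1-\e)(\om'-\om)(Y)$.
\end{Lemma}

Now let $H\geq0$ be any selfadjoint operator on $\cH$ with $H\Om=0$, and let
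$\alpha_t=\text{Ad}\,e^{itH}$. Given von Neumann subalgebras
$A_t\subset A\cap\alpha_t(A)$ and $B_t\subset B\cap\alpha_t(B)$, set
\begin{equation}\label{gamma}
\gamma=\limsup_{t\downarrow0}\frac{I_\e(A,B)-I_\e(A_t,B_t)}{t}\ .
\end{equation}

\begin{Prop}\label{enI}
$(1-\e)\|H^{1/2}X_1\Om\|^2\leq2\pi\gamma$.
\end{Prop}
\begin{proof}
Apply Theorem \ref{energy} on $\cK$ with the Hamiltonian
$H\oplus(H\otimes1+1\otimes H)$, taking for $\cN_t$ the algebra generated by
$A_t\otimes B_t$. Since $S(\f\|\mu)$ decreases under restriction,
$S_\cM-S_{\cN_t}\leq I_\e(A,B)-I_\e(A_t,B_t)$. Keep only the first component
of $X\xi$.
\end{proof}

\subsection{The differential inequality.}
\begin{Thm}\label{ineq}
Let $\beta_s$ be implemented by a one-parameter unitary group fixing $\Om$.
Suppose that, for $|s|<s_0$, the algebra $\beta_s(A)$ commutes with $B$,
$\Om$ is separating for $\beta_s(A)\vee B$, and (\ref{ward}) holds for
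$a\in A$ and $b\in B$. Suppose also that $\Om$ is cyclic for $B$, that
$\eta\perp\ker H$, and that
\[
q\equiv\|H^{-1/2}\eta\|^2<\infty\ .
\]
Then $s\to I_\e(\beta_s(A),B)$ is Lipschitz, with constant
$4\|\eta\|\log(1/\e)$. If it is differentiable at $0$ and $\gamma<\infty$,
then
\begin{equation}\label{key}
\Bigl|\frac{d}{ds}I_\e(\beta_s(A),B)\Big|_{s=0}\Bigr|^2
\leq8\pi\,q\,\gamma\ .
\end{equation}
\end{Thm}
\begin{proof}
Let $\pi_s(a\otimes b)=\beta_s(a)b$ and
$\om_s=\langle\Om,\pi_s(\cdot)\Om\rangle$. The marginals of $\om_s$ do not
depend on $s$, so $I_\e(\beta_s(A),B)=I_\e[\om_s]$. By (\ref{ward}), $\om_s$
has the weak$^*$ derivative
\[
\dot\om_s(x)=i\langle\eta,\pi_s(x)\Om\rangle-i\langle\Om,\pi_s(x)\eta\rangle,
\qquad\|\dot\om_s\|\leq2\|\eta\|\ .
\]
Thus $\om_s$ is Lipschitz in norm. Lemma \ref{support}, applied at each
$\om_s$, gives the first assertion.

If we replace $\eta$ by $b\Om$ with $b\in B$, the functional $\dot\om_s$
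becomes $x\to i\om_s((1\otimes b^*)x-x(1\otimes b))$, which is norm
continuous in $s$. Such vectors approximate $\eta$, so $\dot\om_s$ is norm
continuous. Hence $\om_s$ is differentiable in norm, and the derivative can
be evaluated on $Y\in\gC^{**}$.

Using Lemma \ref{support} for both signs of $s$, we find that the derivative
in (\ref{key}) equals $(1-\e)\dot\om_0(Y)$. As $\eta\perp\Om$,
\[
|\dot\om_0(Y)|\leq2|\langle\eta,X_1\Om\rangle|
\leq2\sqrt q\,\|H^{1/2}X_1\Om\|\ .
\]
Proposition \ref{enI} completes the proof.
\end{proof}

In the applications below there is always a double cone in the gap between
the two regions, and this gives the separating property.

\smallskip\noindent
{\it Remark.} The constant $8\pi$ is optimal. Consider a chiral conformal
net on the line, with central charge $c$ and translation generator $H$. Take
$A=\gA(-1,0)$ and $B=\gA(\ell,\infty)$, and call $I(\ell)$ their mutual
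information. If $f=1$ near $[-1,0]$ and $f$ is supported in
$(-\infty,\ell)$, then $\eta=T(f)\Om$ has $q=\frac{c}{48\pi}\int f'^2$. The
infimum is $c/48\pi\ell$. With $A_t=\gA(-1+t,0)$ and
$B_t=\gA(\ell+t,\infty)$ we have $\gamma=(1+\ell)|I_\e'(\ell)|$. So
(\ref{key}) gives
\[
|I_\e'(\ell)|\leq\frac{c\,(1+\ell)}{6\ell}\ .
\]
For a completely rational net with global index $\mu_\gA$ one has
$I(\ell)=\frac c6\log\frac1\ell-\frac12\log\mu_\gA+o(1)$ \cite{LX,X}. Our
bound is attained in the leading term, and the index appears in the next one.

\section{Area law. Conformal case.}
In this section $d\geq3$ and $\gA$ is a conformal net in the sense of
\cite{BGL}, with $\cH\neq\mathbb C\Om$. The tensor $T$ is traceless and
conformally covariant, and (\ref{ward}) is assumed also for the dilation
field $k^\nu=x^\nu$. We use two standard facts. The local algebras are
properly infinite. The conformal Hamiltonian is at least $(d-2)/2$ on
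$\Om^\perp$, by the unitarity bounds \cite{Ma,Mi}.

The two-point function of $T$ is fixed by one constant $C_T$, normalized as
in \cite{OsP}. With $x^\pm=t\pm x^1$ and transverse coordinates
$y\in\R^{d-2}$, this means that at spacelike points
\begin{equation}\label{CT}
\langle T_{++}(x)\Om,T_{++}(0)\Om\rangle
=\frac{C_T}{4}\,\frac{(x^-)^4}{(|y|^2-x^+x^-)^{d+2}}\ .
\end{equation}

For a bounded open convex set $E\subset\R^{d-1}$ containing $0$, put
\[
I^E(L)=I\bigl(\gA(E),\gA(e^LE)'\bigr),\qquad L>0\ .
\]
We write $I(L)$ when $E$ is the unit ball. In the notation of the
introduction, $L=\log(1+\ell/R)$.

\begin{Thm}\label{main}
Let $\gA$ be a conformal net as above.
\begin{itemize}
\item[$(i)$] $I(L)<\infty$ for every $L>0$. With $\kappa_d$ as in
(\ref{kappa}),
\[
\limsup_{L\to0}L^{d-2}I(L)\leq\kappa_d\,C_T\,|S^{d-2}|\ .
\]
\item[$(ii)$] $\liminf_{L\to0}L^{d-2}I(L)>0$.
\item[$(iii)$] For every $E$ as above, $I^E(L)$ is finite and
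$\limsup_{L\to0}L^{d-2}I^E(L)\leq K_E\,C_T$, where $K_E$ depends only on
$E$ and $d$.
\end{itemize}
\end{Thm}

\subsection{The two-point function.}
The two-point function has the form
$\int_{V_+}e^{-ipx}W_{\mu\nu\rho\sigma}(p)\,d^dp$, where $V_+$ is the forward
cone. Covariance, conservation and tracelessness give
\begin{equation}\label{W}
W_{\mu\nu\rho\sigma}=N\,\frac{d-1}{d-2}\,(p^2)^{\frac d2-2}
\Bigl(\frac{\Pi_{\mu\rho}\Pi_{\nu\sigma}+\Pi_{\mu\sigma}\Pi_{\nu\rho}}{2}
-\frac{\Pi_{\mu\nu}\Pi_{\rho\sigma}}{d-1}\Bigr),
\end{equation}
with $\Pi_{\mu\nu}=p_\mu p_\nu-p^2g_{\mu\nu}$ and
$p^2=p_0^2-|\bp|^2$. In particular
\[
W_{0000}=N|\bp|^4(p^2)^{\frac d2-2},\qquad
W_{++++}=Np_+^4(p^2)^{\frac d2-2}\ .
\]
To find $N$, integrate (\ref{CT}) over $y$. The result is
\[
\frac{C_T\,\pi^{\frac d2-1}\Gamma(\frac d2+3)}{4\Gamma(d+2)}\,
(ix^+)^{-\frac d2-3}(ix^-)^{1-\frac d2}\ .
\]
By (\ref{W}) it also equals
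$b\int_0^\infty\!\int_0^\infty p_+^{d/2+2}p_-^{d/2-2}
e^{-i(p_+x^++p_-x^-)}dp_+dp_-$, where
\begin{equation}\label{b}
b\equiv2^{d-3}(2\pi)^{d-2}N,\qquad\text{so that}\qquad
b=\frac{\pi^{\frac d2-1}\,C_T}{4\,\Gamma(d+2)\,\Gamma(\frac d2-1)}\ .
\end{equation}

\subsection{The derivative of the mutual information.}
Let $I_\e(L)$ be the approximation of $I(L)$ defined in Section 2.

\begin{Prop}\label{deriv}
There is a locally bounded Borel function $\Phi_d$ on $(0,\infty)$,
depending only on $d$, such that each $I_\e$ is locally Lipschitz and
\[
0\leq-I_\e'(L)\leq C_T\,\Phi_d(L)
\]
wherever the derivative exists. Moreover
$\limsup_{L\to0}L^{d-1}\Phi_d(L)\leq(d-2)\kappa_d|S^{d-2}|$.
\end{Prop}
\begin{proof}
Let $r=|\bx|$, and let $\cO(t_1,t_2)=\{t-r>t_1,\ t+r<t_2\}$ be the double
cone over an interval of the time axis. For $a_->a_+>0$ take
\[
A=\gA(\cO(-1,1)),\qquad B=\gA(\cO(-1-a_-,1+a_+))'\ .
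\]
The M\"obius group of the time axis acts by conformal transformations. So
the cross ratio of the four endpoints determines $I_\e(A,B)$, which equals
$I_\e(L)$ with
\[
\sinh^2\frac L2=\frac{a_+a_-}{2(2+a_++a_-)}\ .
\]
Let $H$ be the Minkowski Hamiltonian and $\beta_s$ the translation of $A$
to the past by $s$. Take
\[
A_t=\gA(\cO(-1+t,1)),\qquad B_t=\gA(\cO(-1-a_-,1+a_++t))'\ .
\]
These two motions change $L$ at the rates
\[
L_s=\tanh\frac L2\Bigl(\frac1{a_+}-\frac1{a_-}\Bigr),\qquad
L_t=\tanh\frac L2\Bigl(\frac1{a_+}+\frac1{a_-}+\frac12
-\frac{1}{2+a_++a_-}\Bigr).
\]
Let $G(t,r)$ be a real smooth function of integral $1$, compactly supported
in the gap
\[
1<t+r<1+a_+,\qquad1<r-t<1+a_-\ .
\]
Then $f(t,\bx)=\int_{|\bx|}^\infty G(t,r)\,dr$ is adapted to time
translations. The vector $\eta=\pm T_{00}(f)\Om$ has
\begin{equation}\label{q}
q=N\int_{V_+}\frac{|\bp|^4}{p_0}\,(p^2)^{\frac d2-2}\,|\hat f(p)|^2d^dp<\infty .
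\end{equation}
Since $L_s\neq0$, Theorem \ref{ineq} shows that $I_\e$ is locally Lipschitz.
At a point of differentiability $\gamma=|I_\e'|L_t$, so (\ref{key}) gives
\[
|I_\e'(L)|\leq8\pi\,q\,L_t/L_s^2\ .
\]
The right hand side is $C_T$ times a quantity independent of the net. Define
$\Phi_d(L)$ as the infimum of that quantity over all $a_\pm$ and $G$ with
the given $L$. A given $G$ remains admissible when $a_\pm$ vary slightly.
Hence $\Phi_d$ is upper semicontinuous, thus Borel and locally bounded.

For the asymptotics, fix $\lambda>1$ and put $a_+=\ell/\lambda$,
$a_-=\lambda\ell$. As $\ell\to0$,
\[
L\sim\ell,\qquad L_s\to\tfrac12(\lambda-\lambda^{-1}),\qquad
L_t\to\tfrac12(\lambda+\lambda^{-1})\ .
\]
Write $t+r=1+a_+y_+$ and $r-t=1+a_-y_-$. Choose
$G\,dt\,dr=g_+(y_+)g_-(y_-)\,dy_+dy_-$ with $g_\pm\in C_c^\infty(0,1)$ of
integral $1$. With $n=d-1$ and $k=|\bp|$,
\[
\hat f(p)=\int e^{ip_0t}\,G(t,r)\,(2\pi r/k)^{n/2}J_{n/2}(kr)\,dt\,dr\ .
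\]
The function $\sqrt x\,J_{n/2}(x)$ is bounded, and equals
$\sqrt{2/\pi}\cos(x-\phi)+O(1/x)$ for a constant $\phi$. Integration by
parts in $t$ gives $|\hat f|\leq C_jk^{-d/2}(1+\ell p_0)^{-j}$ for every
$j$. Also $(p^2)^{d/2-2}$ is locally integrable. After rescaling $p$ by
$\ell$, dominated convergence therefore allows us to replace $\hat f$ in
(\ref{q}) by
\[
(2\pi)^{\frac d2-1}k^{-\frac d2}
\bigl(e^{i\phi}\hat G(p_0,k)+e^{-i\phi}\hat G(p_0,-k)\bigr),\qquad
\hat G(p_0,k)=\int e^{i(p_0t-kr)}G\,dt\,dr\ .
\]
In the squared modulus, the cross term carries the factor $e^{2ik/\ell}$
after rescaling. It disappears by the Riemann--Lebesgue lemma. The other two
terms combine into an integral over $k\in\R$. In the variables
$(p_0\mp k)/2=\lambda^{\pm1}p_\pm/\ell$ we obtain
\[
\lim_{\ell\to0}\ell^{d-1}q=b\,|S^{d-2}|\int_0^\infty\!\!\int_0^\infty
\frac{(\lambda p_+-p_-/\lambda)^2}{\lambda p_++p_-/\lambda}\,
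(p_+p_-)^{\frac d2-2}\,|\hat g_+(p_+)\hat g_-(p_-)|^2dp_+dp_-\ .
\]
Letting $\lambda\to\infty$, we find
\begin{equation}\label{prod}
\limsup_{L\to0}L^{d-1}C_T\Phi_d(L)\leq16\pi b\,|S^{d-2}|
\int_0^\infty p^{\frac d2-1}|\hat g_+|^2dp
\int_0^\infty p^{\frac d2-2}|\hat g_-|^2dp\ .
\end{equation}

For $\nu>0$, the probability density $g$ proportional to
$(y(1-y))^{\nu-1/2}$ on $(0,1)$ has
$|\hat g(p)|=\Gamma(\nu+1)(4/p)^\nu|J_\nu(p/2)|$. Since
$\int_0^\infty J_\nu(x)^2dx/x=1/2\nu$,
\[
\int_0^\infty p^{2\nu-1}|\hat g|^2dp
=\tfrac12\,4^{2\nu}\,\Gamma(\nu)\Gamma(\nu+1)\ .
\]
We can come arbitrarily close to this value, or below it, with test
functions: shrink the support slightly and convolve with a smooth
probability density. Take $\nu=d/4$ for $g_+$ and $\nu=(d-2)/4$ for $g_-$.
By the duplication formula, the product of the two values is
$2^{d-2}\pi\,\Gamma(\frac d2+1)\Gamma(\frac d2-1)$. By (\ref{b}), the right
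hand side of (\ref{prod}) becomes
\[
\frac{2^d\pi^{\frac d2+1}\Gamma(\frac d2+1)}{\Gamma(d+2)}\,C_T|S^{d-2}|
=(d-2)\,\kappa_d\,C_T|S^{d-2}|\ .\qedhere
\]
\end{proof}

\subsection{Finiteness.}
\begin{Lemma}\label{finite}
$I(L)<\infty$ for some $L$.
\end{Lemma}
\begin{proof}
For large $L$ the split property makes $\om$ a normal state of
$A\bar\otimes B$, where $A$ and $B$ are the two algebras in $I(L)$. The
state $\f$ is faithful on this algebra, so
$\theta\equiv1-\frac12\|\om-\f\|>0$. Choose such an $L$ at which all the
functions $I_\e$, $\e=1/3,1/4,\dots$, are differentiable. Below, $C$ denotes
constants independent of $\e$.

Apply Proposition \ref{enI} with the conformal Hamiltonian. Its flow moves
the endpoints on the time axis smoothly. So $A_t$ and $B_t$ can be taken of
the form used above, with parameter $L+O(t)$. By Proposition \ref{deriv},
$\gamma\leq C$. The spectral gap then gives $\|(X_1-\om(X))\Om\|^2\leq C$.
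Since $\|X\|\leq\log(1/\e)$,
\[
\|(X-\om(X))\xi\|^2\leq C+4\e\log^2\e\leq C\ .
\]
Let $P$ be the spectral measure of $-\log\Delta_\cM$ in $\xi$. By
(\ref{araki}), its mean is $S(\psi\|\mu)$ and its variance is at most $C$.
Furthermore $\int e^{-y}dP=\mu(1)=1$. If $\xi_\psi$ and $\xi_\mu$ are the
representatives of the two states in the natural cone, the
Powers--St{\o}rmer inequality gives
\[
\int e^{-y/2}dP=\langle\xi_\psi,\xi_\mu\rangle
\geq1-\tfrac12\|\psi-\mu\|\geq\theta\ .
\]
By the Schwarz inequality $\theta\leq e^{-y_0/2}+P(y\leq y_0)^{1/2}$. So
$P(y\leq y_0)\geq\theta^2/4$ for $y_0=2\log(2/\theta)$. Chebyshev's
inequality now bounds the mean of $P$ uniformly in $\e$, and the lemma
follows from (\ref{lim}).
\end{proof}

\noindent
{\it Proof of Theorem \ref{main}.}
$(i)$ Integrate Proposition \ref{deriv} and let $\e\to0$. For $L<L_0$,
\[
I(L_0)\leq I(L)\leq I(L_0)+C_T\int_L^{L_0}\Phi_d(L')\,dL'\ .
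\]
Lemma \ref{finite} gives finiteness for all $L$, and the asymptotic bound on
$\Phi_d$ gives the rest.

$(ii)$ We follow the idea of \cite{HS}, which is to add up the entanglement
of many small pairs. Take two unit balls $E_1,E_2$ with centers at distance
$4$, and unital embeddings $j_i$ of the matrix algebra $M_2$ in $\gA(E_i)$.
Some unit vector in $\cH$ induces the singlet state on $M_2\otimes M_2$. By
cyclicity it is approximated by $a\Om/\|a\Om\|$ with $a\in\gA(E_1)$ and
$\|a\|\leq1$. Let $x^\circ$ denote the upper $2\times2$ block of
$x\in M_3$, and define the unital completely positive map
\[
\Theta(x)=a^*j_1(x^\circ)a+x_{33}(1-a^*a)\ .
\]
The state $\langle\Om,\Theta(x)j_2(x')\Om\rangle$ on $M_3\otimes M_2$ is
entangled, because a local projection turns it into a state near the
singlet. By \cite{BCY}, its squashed entanglement $e_0$ is positive.

Dilate this configuration by the factor $2L$. For small $L$ we can place
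$n\geq\text{const}\cdot L^{2-d}$ disjoint Euclidean copies of it, each with
one ball inside the unit sphere and the other outside the sphere of radius
$e^L$. The corresponding maps have commuting ranges, so their product is
completely positive. Squashed entanglement is superadditive and at most half
the mutual information \cite{CW}. By monotonicity, $I(L)\geq2ne_0$.

$(iii)$ Let $E$ contain the ball of radius $r_0$ about $0$. Choose $L_0$ so
large that two concentric balls of different radii fit between $E$ and
$e^{L_0}E$. Then $I^E(L_0)<\infty$ by $(i)$. Let $L\leq L_0$, and denote by
$K$ constants depending only on $E$ and $d$.

Apply Theorem \ref{ineq} with the dilations for $\beta$ and the Minkowski
Hamiltonian for $H$. By convexity we may take
\[
A_t=\alpha_{t/2}\,\gA\bigl((1-\tfrac{t}{2r_0})E\bigr),\qquad
B_t=\alpha_{t/2}\,\gA\bigl((1+\tfrac{t}{2r_0})e^LE\bigr)'\ .
\]
Then $\gamma=|dI^E_\e/dL|/r_0$, so $|dI^E_\e/dL|\leq8\pi q/r_0$ almost
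everywhere.

The gap has width at least $8\delta$, where $\delta=Lr_0/8$. Fix $g$ of
integral $1$ supported in $(-1,1)$, and put
$g_\delta(t)=\delta^{-1}g(t/\delta)$. Take
$f^\nu=x^\nu g_\delta(t)\chi(\bx)$, where $\chi=1$ within distance $2\delta$
of $E$, $\chi=0$ beyond distance $4\delta$, and $|\nabla\chi|\leq K/\delta$.
The collar has volume at most $K\delta$. Hence the gradients of $\chi$ and
$x^i\chi$ have squared $L^2$ norms at most $K/\delta$. By (\ref{W}),
$|W_{0\nu0\sigma}|\leq KC_T\,p_0^2|\bp|^2(p^2)^{d/2-2}$. Also
\[
\int_{|\bp|}^\infty p_0\,(p^2)^{\frac d2-2}(1+\delta p_0)^{-2d}\,dp_0
\leq K\delta^{2-d}\ .
\]
Plancherel's theorem gives $q\leq KC_TL^{1-d}$. Integrate from $L$ to $L_0$
and let $\e\to0$. \qed

\section{Area law. Massive case.}
Now $d\geq2$, no conformal symmetry is assumed, and there is a mass gap
$m_0>0$. In the rest frame of a momentum, $T$ has only spatial components,
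of spin $2$ and $0$. Both contribute to the energy density with the factor
$|\bp|^4$. Hence
\begin{equation}\label{KL}
\|T_{00}(f)\Om\|^2=\int d\rho(m)\int\frac{d^{d-1}\bp}{(2\pi)^{d-1}2p_0}\,
|\bp|^4\,|\hat f(p_0,\bp)|^2,\qquad p_0=\sqrt{m^2+|\bp|^2},
\end{equation}
for a positive tempered measure $\rho$ on $[m_0,\infty)$.

\begin{Thm}\label{massive}
Let $E_+,E_-\subset\R^{d-1}$ be open sets separated by a slab of width
$\ell$ and contained in a ball of radius $R\geq\max(\ell,1/m_0)$. For every
$k\geq0$,
\[
I(\gA(E_+),\gA(E_-))\leq K\,R^{d-2}
\int\frac{\log(2+\frac1{m\ell})}{(1+m\ell)^k}\,d\rho(m)\ ,
\]
where $K$ depends only on $d$ and $k$.
\end{Thm}

The integral is finite for large $k$. If $d\geq3$ and $\rho$ has the
canonical growth $\rho([0,m])\leq c\,m^{d-2}$, the bound is
$\text{const}\cdot c\,(R/\ell)^{d-2}$.

To prove the theorem we pull the regions apart while enlarging them. Assume
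that $E_\pm\subset\{\pm x^1>\ell/2\}$, and let $E_\pm^r$ be the open
$r$-neighborhoods. For $r>0$ and $\ell+x-2r>0$ put
\[
\Psi(x,r)=I_\e\bigl(\gA(E_+^r+xe_1),\gA(E_-^r)\bigr)\ .
\]
Let $H$ be the Hamiltonian, and let $q(x,r)$ be the infimum of
$\|H^{-1/2}\eta\|^2$ over the vectors $\eta$ in (\ref{ward}) for this pair
of regions and translations along $e_1$.

\begin{Lemma}\label{harnack}
Let $r(x)$ be smooth, with $r(0)=0$ and $\theta(x)\equiv r'(x)>0$, and let
$y_0>0$. Suppose that $\ell+x>2(r(x)+y_0)$ on $[0,x_1]$. Suppose also that
$q(x,r(x)+y)\leq\bar q(x)$ for $0<y<y_0$, with $\bar q$ continuous. Then
\[
I_\e(\gA(E_+),\gA(E_-))\leq\Psi(x_1,r(x_1)+y_0)
+\pi\int_0^{x_1}\frac{\bar q(x)}{\theta(x)}\,dx\ .
\]
\end{Lemma}
\begin{proof}
The function $\Psi$ is bounded and increasing in $r$. By Theorem \ref{ineq}
it is Lipschitz in $x$, locally uniformly in $r$. For $A_t$ and $B_t$ take
the algebras with parameter $r-t/2$, translated in time by $t/2$. Then
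$\gamma=\frac12\partial_r\Psi$ wherever this derivative exists. So, almost
everywhere,
\[
|\partial_x\Psi|\leq\sqrt{4\pi\bar q\,\partial_r\Psi}
\leq\theta\,\partial_r\Psi+\pi\bar q/\theta\ .
\]
The distributional derivative of an increasing function dominates its
pointwise derivative. Hence
$(\partial_x+\theta\,\partial_r)\Psi\geq-\pi\bar q/\theta$ as distributions.
Thus, for almost all $0<y<y_0$ and almost all $0<x'<x''<x_1$,
\[
\Psi(x',r(x')+y)\leq\Psi(x'',r(x'')+y)+\pi\int_0^{x_1}\bar q/\theta\,dx\ .
\]
If $x'<y$, the regions on the left contain $E_\pm$. If $x''$ is close to
$x_1$, those on the right are contained in the regions with parameters
$(x_1,r(x_1)+y_0)$.
\end{proof}

To estimate $q$, take $f^0=0$ and $f^i=g_\delta(t)\,\partial_iv(\bx)$, with
$g_\delta$ as in the previous section and $v\in C_c^\infty(\R^{d-1})$. We
require $\nabla v=e_1$ within distance $2\delta$ of $E_+^r+xe_1$, and $v=0$
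within distance $2\delta$ of $E_-^r$. By conservation,
$\eta=\pm T_{00}(g_\delta'v)\Om$. Then (\ref{KL}) and Plancherel's theorem
give
\begin{equation}\label{qm}
q(x,r)\leq\frac12\,\|\nabla^2v\|_2^2
\int\sup_{p\geq m}|\hat g(\delta p)|^2\,d\rho(m)\ ,
\end{equation}
where $\nabla^2$ is the Laplacian.

\smallskip\noindent
{\it Proof of Theorem \ref{massive}.}
Choose
\[
r(x)=\frac{x}{4(1+x/R)},\qquad\theta(x)=\frac{1}{4(1+x/R)^2},\qquad
y_0=\frac\ell4\ .
\]
With $s=\ell+x$, the gap is at least $s/2$. Take $\delta=s/10$ and
$v=w(x^1)\chi(\bx)$. Here $w$ vanishes to the left of the gap, and $w''$ is
a bump of integral $1$ and width comparable with $s$ in the middle of the
gap. The cutoff $\chi$ equals $1$ near both regions and varies on the scale
$R+s$. Then
\[
\|\nabla^2v\|_2^2\leq K\bigl((R+s)^{d-2}s^{-1}+(R+s)^{d-3}\bigr)
\leq K(R+s)^{d-2}s^{-1}\ .
\]
Since $\hat g$ decreases rapidly, (\ref{qm}) allows the choice
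\[
\bar q=K\,\frac{(R+s)^{d-2}}{s}\int(1+ms)^{-d-k-1}d\rho(m)\ .
\]
On the support of $\rho$ we have $1+s/R\leq1+ms$. Therefore
\[
\pi\int_0^\infty\frac{\bar q}{\theta}\,dx\leq KR^{d-2}\int d\rho(m)
\int_\ell^\infty\frac{ds}{s\,(1+ms)^{k+1}}\ ,
\]
and this is at most the bound in the statement.

It remains to show that $\Psi(x_1,r(x_1)+y_0)\to0$ as $x_1\to\infty$. As
$r(x)\leq R/4$, one region stays in a fixed double cone $\cO$, while the
other goes to spacelike infinity. By the split property, $\om$ is normal on
$\gA(\cO)\bar\otimes\gA(\tilde\cO)'$. So it is a norm limit of finite sums
of normal product functionals. If the double cones $\cO_n$ exhaust
spacetime, the algebras $\gA(\cO_n)'$ decrease to $\mathbb C$. Hence every
normal functional $\phi$ satisfies
$\|(\phi-\phi(1)\om)|_{\gA(\cO_n)'}\|\to0$. It follows that
$\|\om-\f\|\to0$ on our pair of regions. Lemma \ref{support} with $\om'=\f$
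gives $I_\e\leq2\log(1/\e)\|\om-\f\|\to0$. Now apply Lemma \ref{harnack} and
let $\e\to0$. \qed

\smallskip
For $d=2$ the bound does not depend on $R$. We can then define the mutual
information $I_W(\ell)$ of two wedges at distance $\ell$ as the supremum of
$I(\gA(E_+),\gA(E_-))$ over bounded intervals at distance at least $\ell$.
The number $c=12\pi\rho([m_0,\infty))$ is the ultraviolet central charge, as
defined by the spectral representation \cite{CFL}.

\begin{Cor}\label{ctheorem}
Let $d=2$. Then $I_W(\ell)$ is finite for every $\ell>0$. If $c<\infty$,
then
\[
0\leq I_W(\ell)-I_W(\ell')\leq\frac c3\log\frac{\ell'}{\ell},
\qquad0<\ell<\ell'\ .
\]
\end{Cor}
\begin{proof}
Finiteness follows from Theorem \ref{massive}. In (\ref{qm}) take $g\geq0$,
so that $|\hat g|\leq1$. Let $\delta\to0$, let $w''$ become constant on the
gap, and let the scale of $\chi$ tend to infinity. We get
$q\leq c/(24\pi s)$, where $s$ is the width of the gap. Apply Lemma
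\ref{harnack} with $r(x)=x/4$ and $s=\ell-2y_0+x/2$, stopping when
$s=\ell'$. This gives
\[
I_\e(\gA(E_+),\gA(E_-))\leq I_W(\ell')+\frac c3\log\frac{\ell'}{\ell-2y_0}\ .
\]
Let $y_0\to0$ and $\e\to0$, and take the supremum over $E_\pm$.
\end{proof}

\section{Outlook. Black hole entropy.}
The comments in this section are not theorems. Susskind and Uglum, and
Jacobson \cite{SU,J}, argued that the entanglement entropy of matter across
a horizon is accounted for by the renormalization of Newton's constant. That
renormalization is governed by the two-point function of the stress-energy
tensor. Theorems \ref{main} and \ref{massive} give a flat space inequality
in this direction: a theory cannot have a large entanglement per unit area
unless this two-point function is large. In that picture, the logarithms of
Jones indices in \cite{L} are finite increments on top of the area term.

Three questions are left open. We have not proved that $L^{d-2}I(L)$ has a
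limit; the superadditivity inequality of \cite{CTT} suggests that it does.
We do not expect $\kappa_d$ to be the best constant for $d\geq3$. Finally,
our proof needs a positive Hamiltonian and a symmetry that separates the two
regions. For this reason it does not yet cover closed surfaces in
non-conformal theories, or the Hartle--Hawking state on the Schwarzschild
spacetime.

\appendix
\section{Appendix. A supporting functional for the entropy.}
We prove Lemma \ref{support}. For positive functionals of $\gC$ put
\[
\cJ(\alpha,\beta)=S(\alpha\|\alpha+\beta)+S(\beta\|\alpha+\beta)\ .
\]
Here $S$ is the homogeneous extension of relative entropy, given by
$\text{Tr}\,\alpha(\log\alpha-\log\beta)$ for matrices. We use its
monotonicity, its subadditivity and Donald's identity \cite[Ch.~5]{OP}:
\begin{equation}\label{donald}
S(\alpha\|\nu)+S(\beta\|\nu)=\cJ(\alpha,\beta)+S(\alpha+\beta\|\nu)\ .
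\end{equation}

\begin{Lemma}\label{cont}
$\cJ(\alpha,\beta)$ is norm continuous in $\alpha$.
\end{Lemma}
\begin{proof}
This is a version of the argument in \cite{AF}. For $\nu\geq0$, two
applications of (\ref{donald}) give
\[
\cJ(\alpha+\nu,\beta)+\cJ(\alpha,\nu)
=\cJ(\alpha,\beta)+\cJ(\alpha+\beta,\nu)\ .
\]
By monotonicity, $0\geq\cJ(\alpha,\nu)\geq\cJ(\alpha(1),\nu(1))$, the last
term being computed on $\mathbb C$. So $\cJ(\alpha,\nu)\to0$ as
$\|\nu\|\to0$, uniformly for bounded $\alpha$. Hence adding a small positive
functional to $\alpha$ changes $\cJ(\alpha,\beta)$ by a small amount. Now
use $\alpha+(\alpha'-\alpha)_+=\alpha'+(\alpha'-\alpha)_-$.
\end{proof}

\noindent
{\it Proof of Lemma \ref{support}.}
Put $\alpha=\e\psi$ and $\beta=(1-\e)\f$, so that $\mu=\alpha+\beta$. Then
$\cJ(\alpha,\beta)-\e I_\e[\om]$ depends only on $\e$. Replacing $\om$ by
$\om'$ changes $\alpha$ by $\e(1-\e)(\om'-\om)$. It therefore suffices to
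show that
\begin{equation}\label{tangent}
\cJ(\alpha',\beta)\geq\alpha'(Y)+S(\beta\|\mu)
\end{equation}
for all positive $\alpha'$, with equality at $\alpha'=\alpha$.

Write $\gC^{**}=\cM\oplus\cM^\perp$. Both $\beta$ and $Y$ live on $\cM$, so
the component of $\alpha'$ on $\cM^\perp$ contributes to neither side. We
may thus assume that $\alpha'$ is a normal functional of $\cM$. As $\alpha$
is faithful on $\cM$, the functionals dominated by a multiple of $\alpha$
are norm dense among the positive normal ones. By Lemma \ref{cont} we may
assume that $\alpha'$ is one of these, and then all the entropies below are
finite.

By (\ref{araki}), $S(\alpha'\|\mu)=S(\alpha'\|\alpha)+\alpha'(Y)$. Together
with (\ref{donald}) this gives
\[
\cJ(\alpha',\beta)=\alpha'(Y)+S(\beta\|\mu)
+\bigl[S(\alpha'\|\alpha)-S(\alpha'+\beta\,\|\,\alpha+\beta)\bigr]\ .
\]
The bracket is non-negative by subadditivity, and it vanishes at
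$\alpha'=\alpha$. \qed

\end{document}
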